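\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Embedded Eigenvalues]{Embedded Eigenvalues and Compactly Supported Modes
in Smooth Anisotropic Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

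\begin{abstract}
A free vibration of a smooth isotropic elastic medium cannot be confined
to a bounded part of the medium.
It is shown that anisotropy, however weak, makes this possible.
Every homogeneous isotropic elasticity tensor on $\R^3$ has arbitrarily small,
smooth, compactly supported perturbations for which the reduced elastic wave
equation has a nonzero solution of compact support.
The density stays constant, and the frequency can be prescribed.
Consequently, smooth elastic media can have eigenvalues embedded in the
essential spectrum, can fail to be approximately controllable from the
whole boundary in any time, and can have flat bands when they are periodic.
\end{abstract}

\maketitle

\section{Introduction}

Rellich~\cite{Rellich} proved that a square integrable solution of the
Helmholtz equation outside a ball is zero.
His theorem is the first step in the standard proof that a locally perturbed
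medium has no positive eigenvalues: an eigenfunction must have compact support.
The second step is unique continuation.
For scalar second order equations both steps are available under weak
regularity assumptions, \cite{KochTataru}.
Weck~\cite{Weck} supplied the second step for inhomogeneous isotropic
elastic media. For anisotropic media the question whether positive
eigenvalues occur was left open; see \cite{Leis} for the classical theory.

We answer this question by constructing smooth anisotropic media which
carry a compactly supported time-harmonic wave.
The same examples decide two related questions, one in control theory
and one on periodic operators.

The earlier results on elasticity all exclude such waves.
Unique continuation for the isotropic system was studied further in
\cite{DehmanRobbiano}, \cite{AlessandriniMorassi}, and \cite{LNUW}.
Nakamura and Wang~\cite{NakamuraWang} treated plane anisotropic media under
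a structural hypothesis on the principal symbol.
Eller, Isakov, Nakamura, and Tataru~\cite{EINT} extended Tataru's uniqueness
theorem~\cite{Tataru} to isotropic elastodynamics; this implies approximate
controllability from the boundary.
For general anisotropy one has relied on Holmgren's theorem,
and hence on (piecewise) analytic coefficients, as in \cite{CNO}.
Birman and Suslina~\cite{BirmanSuslina} proved absolute continuity of the
spectrum for periodic isotropic media with constant shear modulus.

Let $\Def u=(\nabla u+\nabla u^T)/2$ be the strain of a displacement $u$
on $\R^3$.
By an elasticity tensor we mean a real $C^\infty$ field $C$ of positive definite
selfadjoint endomorphisms of the space of symmetric matrices.
Thus $C$ has all the symmetries $C^{ijk\ell}=C^{jik\ell}=C^{k\ell ij}$,
and it is strongly convex.
A homogeneous isotropic tensor has the form
\[
C_*E=2\mu_* E+\lambda_*(\tr E)\Id,\qquad \mu_*>0,\quad 3\lambda_*+2\mu_*>0.
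\]
We take the density equal to one. Our main result is the following.

\begin{thm}
\label{thm-main}
Let $C_*$ be homogeneous and isotropic, and let $\omega>0$, $\eps>0$.
There exist an elasticity tensor $C$ on $\R^3$ and a real vector field
$u\in C_c^\infty(\R^3)$, $u\neq 0$, such that
\begin{equation}
\label{eq-main}
\divg(C\Def u)+\omega^2u=0\quad\text{in }\R^3,
\end{equation}
$C-C_*$ has compact support, and $\sup|C-C_*|\leq\eps$.
\end{thm}

The support of $u$ is the shell between two tori of revolution.
Dilating an example lowers its frequency and makes any finite number of
derivatives of $C$ small. So smallness in a $C^N$ norm does not help.

\begin{cor}
\label{cor-main}
Let $C_*$ be homogeneous and isotropic, $N\geq 0$, and $\eps>0$.
Each of the following holds for some elasticity tensor $C$ with
$\|C-C_*\|_{C^N(\R^3)}\leq\eps$.
\begin{enumerate}
\item[(i)] $C=C_*$ outside a ball, and the selfadjoint operator
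$-\divg C\Def$ in $L^2(\R^3)$ has an eigenvalue in the interior of
its essential spectrum $[0,\infty)$.
\item[(ii)] There is a ball $B$ in which the equation
$\partial_t^2v=\divg(C\Def v)$ has a nonzero smooth solution that
vanishes near $\partial B$ for all times.
The displacements which can be reached from rest by forcing at $\partial B$,
in arbitrary time, are not dense in $L^2(B)$.
\item[(iii)] $C$ is periodic, and $-\divg C\Def$ has an eigenvalue of
infinite multiplicity in $L^2(\R^3)$.
\end{enumerate}
\end{cor}

In case (i) the time-harmonic scattering problem loses uniqueness,
whatever radiation condition is imposed.
In case (ii) no damping at the boundary makes all waves decay.

The closest earlier examples concern other equations.
Pli\'s~\cite{Plis} found a smooth scalar elliptic equation of fourth order in $\R^3$
with a compactly supported solution.
Filonov~\cite{Filonov}, following Miller~\cite{Miller},
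constructed a compactly supported eigenfunction of a scalar divergence form
operator, and Demchenko~\cite{Demchenko} treated Maxwell's equations.
In these second order examples the coefficients are not Lipschitz continuous.
From Pli\'s we take the scheme of a cascade of exponential solutions in thin layers,
driven by a square root branching of the characteristic roots,
and the use of a toroidal shell; see also \cite{Hormander}.
Errors are absorbed into the leading coefficients as in \cite{Miller}
and \cite{Filonov}.
The passage from such an example to a periodic one is that of \cite{Kuchment}.

The difficulty particular to Theorem~\ref{thm-main} is that elasticity operators
have no free lower order terms, and that their class is not preserved by
changes of coordinates.
An example on a flat torus therefore cannot be bent into $\R^3$.
At wave number $\lambda$ the curvature causes errors of relative size $1/\lambda$,
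and absorbing these directly would not give smooth coefficients.
We remove them to infinite order by constructing evanescent quasimodes
on the curved tori.
As in the theory of surface waves and surface quasimodes,
\cite{Stroh}, \cite{Hansen}, the decay rates are eigenvalues of the
acoustic tensor, regarded as a quadratic matrix polynomial in the normal variable.
The remaining errors are removed exactly, using a local right inverse of the
divergence which is available on fields of fixed azimuthal order.

Section~\ref{sect-pencil} exhibits nearly isotropic tensors whose decay rates branch.
Section~\ref{sect-shell} describes the shell and reduces the theorem to the
construction of an approximate solution whose strain does not vanish.
The quasimodes are constructed in section~\ref{sect-quasi}, and they are
assembled near the two faces of the shell in section~\ref{sect-cascade}.
In section~\ref{sect-centre} the two cascades are joined by shear waves.
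Theorem~\ref{thm-main} and Corollary~\ref{cor-main} are proved in
section~\ref{sect-proof}.

\section{Branching of the Decay Rates}
\label{sect-pencil}

Dividing $C_*$ by $\mu_*$ we may assume
\[
C_*E=2E+(b-1)(\tr E)\Id,\qquad b>1/3.
\]
From now on $\eps>0$ is small, depending on $b$.
We write $A\lesssim B$ if $A\leq MB$ with $M$ depending only on $b$.
The dot product on $\C^3$ is bilinear,
and $v\odot w=(v\otimes w+w\otimes v)/2$.
The acoustic tensor of $C$ is the symmetric matrix defined by
$c(\zeta)a=\big(C(a\odot\zeta)\big)\zeta$.
Set $d(\theta)=(\cos\theta,\sin\theta,0)$, and
\[
d_\pm=d(\pm\pi/4),\qquad
P_\pm=(id_\pm+e_3)\odot(id_\pm+e_3).
\]

Consider the orthotropic tensor
\[
C_pE=C_*E+p\diag(E_{11},-E_{22},0),\qquad p>0.
\]
Its acoustic tensor is
\begin{equation}
\label{eq-cp}
c_p(\zeta)=(\zeta\cdot\zeta)\Id+b\,\zeta\otimes\zeta+p\diag(\zeta_1^2,-\zeta_2^2,0).
\end{equation}
We evaluate it at $\zeta=id(\theta)+\mu e_3$, where $\mu>0$ is the decay rate.

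\begin{lemma}
\label{lem-branch}
There exist $0<p\leq\eps$, $\mu_0$ with $|\mu_0-1|\leq\eps$, and a smooth real
function $\theta(\mu)$, defined near $\mu_0$, with the following properties.
\begin{enumerate}
\item[(i)] $|\theta(\mu_0)-\pi/4|\leq\eps$, $\theta'(\mu_0)=0$, and $\theta''(\mu_0)\neq0$.
\item[(ii)] At $\zeta_\pm(\mu)=id(\pm\theta(\mu))+\mu e_3$ the matrix $c_p$ has rank two.
Its kernel is spanned by a smooth vector $a_\pm(\mu)$,
and $|\zeta_\pm\odot a_\pm-P_\pm|\leq\eps$ at $\mu_0$.
\item[(iii)] The modulus of $a_\pm\cdot(\partial_{\zeta_3}c_p)(\zeta_\pm)a_\pm$ lies
between two positive multiples of $|\mu-\mu_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=1-\mu^2=-\zeta\cdot\zeta$. By \eqref{eq-cp},
\[
-c_p(\zeta)=D-b\,\zeta\otimes\zeta,\qquad
D=\diag(S+p\cos^2\theta,\;S-p\sin^2\theta,\;S).
\]
Let $\kappa=b/(1+b)$, $v=p\cos2\theta$, and $w=(p^2-v^2)/4$.
Then $D_1D_2=S^2+vS-w$ and $D_2\cos^2\theta+D_1\sin^2\theta=S$. Hence
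\begin{align*}
-\det c_p(\zeta)&=SD_1D_2+b\big(S^2+(S-1)D_1D_2\big)\\
&=(1+b)(\kappa-S)\,F,
\end{align*}
where
\[
F=h(S)-vS+w,\qquad h(S)=S^3/(\kappa-S).
\]
Given a small $S_0>0$, set
\[
v_0=h'(S_0),\qquad w_0=S_0h'(S_0)-h(S_0),\qquad p=(v_0^2+4w_0)^{1/2}.
\]
Define $\theta_0\in(0,\pi/2)$ by $p\cos2\theta_0=v_0$, and let $\mu_0=(1-S_0)^{1/2}$.
As $S_0\to0$ we have $v_0\sim3S_0^2/\kappa$ and $w_0\sim2S_0^3/\kappa$.
It follows that $p/S_0\to0$, $\theta_0\to\pi/4$, and $\mu_0\to1$.

For this $p$, regard $F$ as a function of $\theta$ and $S$. At $(\theta_0,S_0)$,
\[
F=\partial_SF=0,\quad \partial_S^2F=h''(S_0)>0,\quad
\partial_\theta F=(2S_0+v_0)\,p\sin2\theta_0>0.
\]
The implicit function theorem gives $\theta(\mu)$ with property (i).
The function $F$ is even in $\theta$, so $\det c_p(\zeta_\pm(\mu))=0$.
Since $p/S_0$ is small, $D$ is invertible.
Therefore the rank is two, and the kernel is spanned by $a_\pm=SD^{-1}\zeta_\pm$.
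At $\mu_0$, both $\zeta_\pm$ and $a_\pm$ tend to $id_\pm+e_3$ as $S_0\to0$.
This proves (ii).

The adjugate of the symmetric matrix $c_p(\zeta_\pm)$ is a nonzero multiple of
$a_\pm\otimes a_\pm$.
So the quantity in (iii) equals $\partial_\mu\det c_p$ up to a smooth nonzero factor.
On the two curves $|\partial_\mu\det c_p|=|\theta'(\mu)\,\partial_\theta\det c_p|$,
and (iii) follows from (i).
\end{proof}

We shall add waves two at a time, and we need to know that their strains
do not cancel. Besides the waves of Lemma~\ref{lem-branch} we use isotropic
shear waves. For $d=d(\theta)$, $d^\perp=d(\theta+\pi/2)$, and $|\varsigma|\leq1$, set
\[
w(d,\varsigma)=d^\perp+\varsigma d-ie_3,\qquad
Q(d,\varsigma)=(id+\varsigma e_3)\odot w(d,\varsigma).
\]
Since $(id+\varsigma e_3)\cdot w(d,\varsigma)=0$, the acoustic tensor $c_*$ of $C_*$ satisfies
\begin{equation}
\label{eq-shear}
c_*(id+\varsigma e_3)\,w(d,\varsigma)=(\varsigma^2-1)\,w(d,\varsigma).
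\end{equation}

\begin{lemma}
\label{lem-indep}
There is an absolute constant $c_0>0$ such that
\[
|\RE(zE+z'E')|\geq c_0(|z|+|z'|),\qquad z,z'\in\C,
\]
if $(E,E')$ is one of the pairs
\[
(P_+,P_-),\quad \big(P_+,Q(d_+,1)\big),\quad \big(\overline{P_+},Q(d_+,-1)\big),
\]
or $\big(Q(d_+,\varsigma),Q(e_1,\varsigma)\big)$ with $|\varsigma|\leq1$.
\end{lemma}

\begin{proof}
By compactness it suffices to show that the real and imaginary parts of $E$ and $E'$
are four linearly independent matrices. We have
\begin{align*}
\IM P_\pm&=2d_\pm\odot e_3, & \RE P_\pm&=e_3\odot e_3-d_\pm\odot d_\pm,\\
\RE Q&=\big(\varsigma d^\perp+(1+\varsigma^2)d\big)\odot e_3, &
\IM Q&=d\odot(d^\perp+\varsigma d)-\varsigma e_3\odot e_3.
\end{align*}
The matrices on the left are odd, and those on the right are even,
under the reflection $e_3\mapsto-e_3$.
So the two columns can be examined separately.
For the first pair independence is clear.
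For the second and third pairs, $d^\perp$ occurs in both parts of $Q$ and in
neither part of $P_+$.
The members of the last pair differ by a rotation through $\pi/4$ about $e_3$.
This rotation turns the nonzero vector $\varsigma d^\perp+(1+\varsigma^2)d$ through $\pi/4$.
It maps the trace-free part of the upper $2\times2$ block of $\IM Q$,
which is not zero, to a matrix orthogonal to it.
\end{proof}

\section{The Elasticity Operator in a Toroidal Shell}
\label{sect-shell}

We first prove the theorem for the frequency
\[
\omega=2\pi\eps^{-3}.
\]
Fix an integer $R\geq1/\eps$.
Let $(r,\varphi,z)$ be cylindrical coordinates on $\R^3$.
Introduce coordinates $x_1\in\R/2\pi R\Z$, $x_2\in\R/2\pi\Z$, and
$x_3=t\in(-\eps,2\eps)$ by
\[
\varphi=x_1/R,\qquad r=R+(1+t)\cos x_2,\qquad z=(1+t)\sin x_2.
\]
The euclidean metric becomes $g=\diag\big((r/R)^2,(1+t)^2,1\big)$.
Thus $|g-\Id|\lesssim\eps$, and each derivative of $g$ is bounded independently of $\eps$.
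We represent displacements and strains by their covariant components,
and forces, stresses, and elasticity tensors by their contravariant components.
Norms and products refer to these arrays of components.

Choose a smooth function $\alpha$ such that $\alpha(\eps-t)=\alpha(t)$,
$\alpha(t)=t$ for $t\leq\eps/3$, and $|\alpha^{(j)}|\lesssim\eps^{1-j}$ for $1\leq j\leq3$.
Let $C_0$ be the tensor field whose array of components is that of $C_p$,
rotated about $e_3$ through the angle $\alpha(t)$.
Here $p$ is given by Lemma~\ref{lem-branch}.
As tensor fields on a subset of $\R^3$, $C_0$ and $C_*$ satisfy
\begin{equation}
\label{eq-C0}
|C_0-C_*|\lesssim\eps.
\end{equation}
Let $c(t,\zeta)$ be the acoustic tensor of the array $C_0$, and set
\begin{equation}
\label{eq-L}
Lu=\divg(C_0\Def u)+\omega^2g^{-1}u=c(t,\partial)u+L_1u+\omega^2g^{-1}u.
\end{equation}
The operator $L_1$ has order one. Its coefficients are formed from $C_0$,
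$\partial_tC_0$, the Christoffel symbols, and the derivatives of the latter.
No coefficient of $L$ depends on $x_1$.

We say that a complex field has type $n$, where $n$ is a positive integer,
if its components are $e^{inx_1}$ times functions of $(x_2,t)$.
The operator $L$ preserves the type.

\begin{lemma}
\label{lem-div}
There is a differential operator $\cS$, depending on $n$, which maps vector fields $f$
of type $n$ to symmetric tensor fields, such that $\divg\cS f=f$. Pointwise,
\[
|\partial^\gamma\cS f|\leq M_\gamma\,n^{|\gamma|-1}
\sum_{|\beta|\leq|\gamma|+2}n^{-|\beta|}|\partial^\beta f|,
\]
where $M_\gamma$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
We use components in the orthonormal cylindrical frame.
On these, $\partial_\varphi$ acts as $im$, where $m=Rn\geq2$.
Define successively
\begin{gather*}
\sigma_{z\varphi}=\frac{rf_z}{im},\qquad
\tilde f=f_\varphi-\partial_z\sigma_{z\varphi},\\
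X=\frac{r(\tilde f+imf_r)}{1-m^2},\qquad
Y=\frac{r(im\tilde f-f_r)}{1-m^2},\\
\sigma_{r\varphi}=X,\qquad \sigma_{rr}=iX/m,\qquad
\sigma_{\varphi\varphi}=\partial_r(r\sigma_{rr})+Y,
\end{gather*}
and $\sigma_{rz}=\sigma_{zz}=0$. Then
\begin{align*}
r(\divg\sigma)_r&=\partial_r(r\sigma_{rr})+im\sigma_{r\varphi}-\sigma_{\varphi\varphi}
 =imX-Y=rf_r,\\
r(\divg\sigma)_\varphi&=\partial_r(r\sigma_{r\varphi})+\sigma_{r\varphi}
 +im\sigma_{\varphi\varphi}+r\partial_z\sigma_{z\varphi}\\
&=X+imY+r\partial_z\sigma_{z\varphi}=rf_\varphi,\\
r(\divg\sigma)_z&=im\sigma_{z\varphi}=rf_z.
\end{align*}
Set $\cS f=\sigma$. Because $r/m=(r/R)/n$, the operator $n\cS$ is a polynomial of
degree at most two in $n^{-1}\partial_{x_2}$ and $n^{-1}\partial_t$.
Its coefficients, and each of their derivatives, are bounded independently
of $n$ and $R$. The estimate follows.
\end{proof}

The next lemma turns an approximate solution into an exact one.
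Formula \eqref{eq-H} is the symmetric secant update of numerical
optimization, \cite{Powell}.

\begin{lemma}
\label{lem-absorb}
Let $u=\RE\sum W$ be a locally finite sum, in $\{0<t<\eps\}$, of smooth fields $W$
each of which has a type. Assume that $E=\Def u$ has no zeros. Set
\begin{equation}
\label{eq-H}
\begin{gathered}
\tau=-\RE\sum\cS LW,\\
H=\frac{\tau\otimes E+E\otimes\tau}{|E|^2}-\frac{(\tau:E)\,E\otimes E}{|E|^4}.
\end{gathered}
\end{equation}
Then $H$ is smooth and has the symmetries of an elasticity tensor,
$|H|\leq3|\tau|/|E|$, and $u$ solves \eqref{eq-main} in $\{0<t<\eps\}$ with $C=C_0+H$.
\end{lemma}

\begin{proof}
The first assertions are evident. The last one holds because
$HE=\tau$ and $\divg\tau=-Lu$.
\end{proof}

It remains to find $u$ such that $|H|\lesssim\eps$, and such that $u$ and $H$ vanish to
infinite order at $t=0$ and at $t=\eps$.

\section{Evanescent Quasimodes}
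\label{sect-quasi}

In this section and the next, $\eps$ is fixed, $k$ is a large integer, and
asymptotic notation refers to $k\to\infty$.
The constants in $O(\cdot)$ may depend on $\eps$. Set
\[
t_k=\frac1{\log k},\qquad \delta_k=t_k-t_{k+1}\sim\frac{t_k^2}{k},\qquad
J_k=[t_k-2\delta_k,t_k+2\delta_k].
\]
On $J_k$ we have $\alpha(t)=t$.
A sequence of smooth functions on $\{t\in J_k\}$ is called slow
if each of its derivatives, including that of order zero,
is bounded by some power of $\log k$.

We choose wave vectors close to the two branching directions, in alternation.
The inequality in (iii) below is where the branching is used.
The decay rates $s_k$ tend to infinity, and yet each of them is smaller than its
predecessor at the points where both are defined.

\begin{lemma}
\label{lem-rates}
For large $k$ there exist $\xi_k=\lambda_kd(\vartheta_k)\in\Z^2\times\{0\}$, $\lambda_k>0$,
and a slow sequence of real functions $\mu_k(t)$, such that, uniformly in $t\in J_k$,
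\begin{enumerate}
\item[(i)] $\vartheta_k-t=(-1)^k\theta(\mu_k(t))$,
\item[(ii)] $|\mu_k-\mu_0|\sim t_k^3$,
\item[(iii)] $s_k=\lambda_k\mu_k$ satisfies $s_k\sim k^3$, and
$s_k-s_{k+1}\geq k^2$ on $J_k\cap J_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_k=\mu_0\pm t_k^3$, with the sign for which $(-1)^k\theta'(m_k)>0$.
Let $\xi_k$ be a point of $\Z^2\times\{0\}$ nearest to
\[
k^3m_k^{-1}\,d\big(t_k+(-1)^k\theta(m_k)\big).
\]
Then $\lambda_k=k^3/m_k+O(1)$ and $\vartheta_k=t_k+(-1)^k\theta(m_k)+O(k^{-3})$.

On the interval $|\mu-m_k|\leq t_k^4$ we have
$(-1)^k\theta'(\mu)\sim|\theta''(\mu_0)|\,t_k^3$.
So $(-1)^k\theta$ maps this interval diffeomorphically onto an interval which
contains a neighbourhood of $(-1)^k\theta(m_k)$ of radius comparable to $t_k^7$.
For $t\in J_k$, the distance from $\vartheta_k-t$ to $(-1)^k\theta(m_k)$ is $O(1/k)$.
Hence (i) defines $\mu_k$, and (ii) holds.
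The equation $\mu_k'=-(-1)^k/\theta'(\mu_k)$ shows that $\mu_k$ is slow.

Furthermore, $\mu_k(t_k)=m_k+O(k^{-3}t_k^{-3})$.
With $M=1/|\mu_0\theta''(\mu_0)|$ we obtain
\[
s_k(t_k)=k^3+O(t_k^{-3}),\qquad s_k'=-(M+o(1))\,k^3t_k^{-3}\quad\text{on }J_k.
\]
Thus $s_k\sim k^3$, and on $J_k\cap J_{k+1}$,
\[
s_k-s_{k+1}=(M+o(1))\,k^3t_k^{-3}\delta_k+O(k^2)=(M+o(1))\,k^2\log k.
\qedhere
\]
\end{proof}

Set $\zeta_k(t)=id(\vartheta_k)+\mu_k(t)e_3$, and
\[
c_k=c(t,\zeta_k),\qquad \dot c_k=(\partial_{\zeta_3}c)(t,\zeta_k).
\]
Let $a_k^0(t)$ be the vector $a_\pm(\mu_k(t))$, $\pm=(-1)^k$,
rotated about $e_3$ through the angle $t$.
By Lemmas~\ref{lem-branch} and \ref{lem-rates}, $a_k^0$ spans the kernel of $c_k$,
and the modulus of $q_k=a_k^0\cdot\dot c_ka_k^0$ is comparable to $t_k^3$.
All these sequences are slow, and so is $1/q_k$. For large $k$,
\begin{equation}
\label{eq-near-P}
|\zeta_k\odot a_k^0-P_\pm|\leq2\eps,\qquad \pm=(-1)^k.
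\end{equation}

Denote by $\cA^\nu$ the class of sequences $f_k$ of smooth functions of
$(x_2,t)\in(\R/2\pi\Z)\times J_k$ such that
\[
\partial_{x_2}^i\partial_t^jf_k=O(k^{j-\nu+\eta})
\quad\text{for all }i,j\geq0\text{ and }\eta>0.
\]
Multiplication by slow sequences and $\partial_{x_2}$ preserve $\cA^\nu$.
The derivative $\partial_t$ lowers $\nu$ by one, and integration from $t_k$ to $t$
raises it by one.

Let $\ell_k$ be a primitive of $s_k$, and put $\Phi_k=i\xi_k\cdot x+\ell_k(t)$.
The gradient of $\Phi_k$ is $\lambda_k\zeta_k$.
On functions of $(x_2,t)$ we get from \eqref{eq-L}
\begin{equation}
\label{eq-conj}
\begin{aligned}
\cP_k&:=\lambda_k^{-2}e^{-\Phi_k}Le^{\Phi_k}\\
&\phantom{:}=c_k+\lambda_k^{-1}\big(\dot c_k\partial_t+B_k\partial_{x_2}+\tilde B_k\big)
+\lambda_k^{-2}L,
\end{aligned}
\end{equation}
with slow matrices $B_k$ and $\tilde B_k$.

\begin{lemma}
\label{lem-amplitude}
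There exist amplitudes $a_k$ such that $a_k-a_k^0\in\cA^1$, and
$\cP_ka_k\in\cA^\nu$ for every $\nu$.
\end{lemma}

\begin{proof}
We omit the index $k$ where possible. Recall that $\lambda$ is comparable to $k^3$.
The matrix $G=c+\overline{a^0}\otimes\overline{a^0}$ is invertible.
Indeed, $c$ is symmetric, so that
\begin{equation}
\label{eq-G}
a^0\cdot Gv=|a^0|^2\,\overline{a^0}\cdot v.
\end{equation}
If $Gv=0$, then $v$ is Hermitian orthogonal to the kernel of $c$ and belongs to it.
This applies at $\mu=\mu_0$ too, and therefore $G^{-1}$ is slow.
By \eqref{eq-G}, $cG^{-1}f=f$ whenever $a^0\cdot f=0$.

We claim that for $f\in\cA^\nu$ there is $v\in\cA^{\nu-2}$ with $f+\cP v\in\cA^{\nu+1}$.
Define
\[
\phi=-\lambda\int_{t_k}^t\frac{a^0\cdot f}{q}\,dt\in\cA^{\nu-2},\qquad
f'=f+\lambda^{-1}(\partial_t\phi)\,\dot ca^0\in\cA^\nu.
\]
Then $a^0\cdot f'=0$. Since $ca^0=0$ and $a^0$ is slow, \eqref{eq-conj} gives
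\[
f+\cP(\phi a^0)-f'\in\cA^{\nu+1}.
\]
The operator $\cP-c$ maps $\cA^\nu$ into $\cA^{\nu+2}$, so
$\cP G^{-1}f'-f'\in\cA^{\nu+2}$.
The claim follows with $v=\phi a^0-G^{-1}f'$.

We have $\cP a^0\in\cA^3$. Applying the claim repeatedly we find $v^\nu\in\cA^\nu$,
$\nu\geq1$, such that $\cP(a^0+v^1+\dots+v^\nu)\in\cA^{\nu+3}$.
Choose $k_\nu\uparrow\infty$ such that
\[
|\partial_{x_2}^i\partial_t^jv_k^\nu|\leq2^{-\nu}k^{j-\nu+1}
\quad\text{if }k\geq k_\nu,\ i+j\leq\nu,
\]
and set $a_k=a_k^0+\sum_{k_\nu\leq k}v_k^\nu$.
For every $\nu$ this differs from $a^0+v^1+\dots+v^\nu$ by an element of $\cA^\nu$.
Since $\cP$ preserves $\cA^\nu$, the lemma is proved.
\end{proof}

\section{The Cascades at the Faces of the Shell}
\label{sect-cascade}

Let $K$ be a large even integer.
For $k\geq K$ fix the constants in the primitives $\ell_k$ by
\[
\ell_K(t_K)=0,\qquad \ell_{k+1}(t_{k+1})=\ell_k(t_{k+1}).
\]
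Set $I_k=[t_{k+1},t_k]$.
Choose cutoffs $0\leq\chi_k(t)\leq1$, of class $\cA^0$, which equal one within
distance $\delta_k/8$ of $I_k$ and are supported within distance $\delta_k/4$ of $I_k$.
For $k=K$ we omit the cutoff on the right, so that $\chi_K=1$ on $J_K\cap\{t\geq t_{K+1}\}$.
Define
\[
U_k=\chi_ke^{\Phi_k}a_k,\qquad
u=\RE\sum_{k\geq K}U_k\quad\text{in }\{0<t\leq t_K\}.
\]
The type of $U_k$ is the first component of $\xi_k$, which lies between
$\lambda_k/2$ and $\lambda_k$.

\begin{prop}
\label{prop-cascade}
If $K$ is sufficiently large, then $\Def u$ has no zeros in $\{0<t\leq t_K\}$,
and the tensor $H$ of \eqref{eq-H} satisfies $|H|\leq\eps$ there.
As $t\downarrow0$, $u$ and $H$ tend to zero uniformly, together with all their derivatives.
\end{prop}

\begin{proof}
The estimates below are uniform in $K\leq k$.
At a point with $t\in I_k$ we have $\chi_k=1$, and at most one further term of the sum,
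$U_{k-1}$ or $U_{k+1}$, is present. For $t\in I_k$,
\[
\ell_k-\ell_{k+1}=\int_{t_{k+1}}^t(s_k-s_{k+1})\,dt,\qquad
\ell_k-\ell_{k-1}=\int_t^{t_k}(s_{k-1}-s_k)\,dt.
\]
Let $j=k\pm1$, $j\geq K$. By Lemma~\ref{lem-rates}(iii),
\begin{equation}
\label{eq-dominate}
\begin{aligned}
\ell_j&\leq\ell_k &&\text{on }I_k\cap\supp\chi_j,\\
\ell_j&\leq\ell_k-k^2\delta_k/10\leq\ell_k-\sqrt k &&\text{on }I_k\cap\supp\chi_j'.
\end{aligned}
\end{equation}

The strain of a single term is
\begin{equation}
\label{eq-strain-U}
\Def U_j=\lambda_je^{\Phi_j}\big(\chi_j\,\zeta_j\odot a_j^0+o(1)\big).
\end{equation}
Consecutive indices have opposite parity.
From \eqref{eq-near-P}, \eqref{eq-dominate}, and Lemma~\ref{lem-indep}
for the pair $(P_+,P_-)$ we get, since $\eps$ is small,
\begin{equation}
\label{eq-lower}
|\Def u|\geq\tfrac12c_0\lambda_ke^{\ell_k}\quad\text{on }I_k.
\end{equation}
Moreover, $\partial^\gamma u=O(k^{3|\gamma|})e^{\ell_k}$ on $I_k$.

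For $|j-k|\leq1$ write
\[
LU_j=\chi_j\lambda_j^2e^{\Phi_j}\cP_ja_j+[L,\chi_j]\,e^{\Phi_j}a_j.
\]
On $I_k$, each derivative of either term is $O(k^{-N})e^{\ell_k}$ for every $N$.
This follows from Lemma~\ref{lem-amplitude} and \eqref{eq-dominate};
the commutator vanishes on $I_k$ if $j=k$.
By Lemma~\ref{lem-div} the same bounds hold for $\tau$.
The tensor $H$ is unchanged when $\tau$ and $E=\Def u$ are both multiplied by $e^{-\ell_k}$.
After this multiplication $|E|$ is bounded from below by \eqref{eq-lower},
each derivative of $E$ grows at most like a power of $k$,
and each derivative of $\tau$ decreases faster than any power of $k$.
Therefore $\partial^\gamma H=O(k^{-N})$ on $I_k$ for all $\gamma$ and $N$.

Finally, $\int_{I_j}s_j\,dt\geq1$ for large $j$.
Hence $\ell_k\leq K-k$ on $I_k$, and all derivatives of $u$ tend to zero as $t\downarrow0$.
\end{proof}

The substitution $t\mapsto\eps-t$ leaves the array $C_0$ unchanged, because
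$\alpha$ is symmetric and $C_p$ is invariant under $e_3\mapsto-e_3$.
It alters only the lower order terms of $L$ and of $\Def$.
Of these terms we have used only that they are smooth and independent of $x_1$.
So the construction also yields fields $\tilde U_k$, $k\geq K$,
with phases $i\xi_k\cdot x+\ell_k(\eps-t)$, such that
Proposition~\ref{prop-cascade} holds for
\[
u=\RE\sum_{k\geq K}\tilde U_k\quad\text{in }\{\eps-t_K\leq t<\eps\}.
\]
In the strains of these fields $P_\pm$ is replaced by its mirror image,
which is $\overline{P_\pm}$.

\section{The Central Layer}
\label{sect-centre}

Across the layer $t_K\leq t\leq\eps-t_K$ the rate of growth has to pass from about
$K^3$ to about $-K^3$. Here the term $\omega^2u$ is needed.
Only finitely many waves occur in this layer, so $H$ will be smooth
as soon as the strain has no zeros.
What we need is a bound for $|H|$ which does not depend on $K$.

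Assume $t_K\leq\eps/4$. Define $\beta_0\in(0,\pi/2)$ by $\omega\cot\beta_0=s_K(t_K)$.
Let $\beta(t)$ be the affine function with $\beta(t_K)=\beta_0$ and
$\beta(\eps-t_K)=\pi-\beta_0$. Set
\[
s=\omega\cot\beta,\qquad \Lambda=(\omega^2+s^2)^{1/2},\qquad
\ell(t)=\int_{t_K}^ts\,dt.
\]
The functions $\Lambda$ and $\ell$ are invariant under $t\mapsto\eps-t$.
We have $0<\beta'/\omega\leq\eps^2$, $s'=-(\beta'/\omega)\Lambda^2$, and
$\Lambda'=-(\beta'/\omega)s\Lambda$. Hence
\begin{equation}
\label{eq-s-deriv}
|s^{(j)}|+|\Lambda^{(j)}|\lesssim\eps^{2j}\Lambda^{j+1},\qquad 1\leq j\leq4.
\end{equation}

Introduce the variable
\[
y=\eps'\int_{t_K}^t\Lambda\,dt,
\]
where $\eps'\in[\eps,2\eps]$ is chosen such that $y(\eps-t_K)$ is an even integer $N$.
This is possible because $\eps\int\Lambda\,dt\geq\pi/\eps$, the integral being taken over the layer.
Let $t^j$ be the point where $y=j$, and put $\Lambda_j=\Lambda(t^j)$,
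$\varsigma_j=s(t^j)/\Lambda_j$. If $|y-j|\leq1$, then \eqref{eq-s-deriv} implies
\begin{equation}
\label{eq-frozen}
|t-t^j|\lesssim(\eps\Lambda_j)^{-1},\qquad
|\Lambda-\Lambda_j|+|s-\varsigma_j\Lambda_j|\lesssim\eps\Lambda_j.
\end{equation}

Fix $0\leq\psi\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\psi(y-j)=1$.
Note that $\psi=1$ near zero.
For $0<j<N$ let $d_j=d_+$ if $j$ is odd and $d_j=e_1$ if $j$ is even.
Let $n_j\in\Z^2\times\{0\}$ be a point nearest to $\Lambda_jd_j$. Define
\begin{gather*}
V_j=\psi(y-j)\,e^{in_j\cdot x+\ell(t)}\,w(d_j,\varsigma_j),\qquad 0<j<N,\\
V_0=\psi(y)\,U_K,\qquad V_N=\psi(y-N)\,\tilde U_K.
\end{gather*}
For large $K$ the interval $0\leq y\leq1$ lies in $J_K$, by \eqref{eq-frozen},
so $V_0$ and $V_N$ are well defined. Set
\[
u=\RE\sum_{j=0}^NV_j\quad\text{in }\{t_K\leq t\leq\eps-t_K\}.
\]
Near the ends of the layer the sum reduces to $U_K$ and to $\tilde U_K$, respectively.
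Together with the two cascades we have thus defined, in $\{0<t<\eps\}$,
a locally finite sum of smooth fields of the kind required in Lemma~\ref{lem-absorb}.

\begin{prop}
\label{prop-centre}
If $K$ is sufficiently large, then $\Def u$ has no zeros in the central layer,
and $|H|\lesssim\eps$ there.
\end{prop}

\begin{proof}
We first show that, for $0\leq j\leq N$, $|y-j|\leq1$, and $|\gamma|\leq2$,
\begin{align}
|\partial^\gamma LV_j|&\lesssim\eps\Lambda^{2+|\gamma|}e^\ell,\label{eq-res-V}\\
\big|\Def V_j-\Lambda e^\ell\,\psi(y-j)\,z_jE_j\big|&\lesssim\eps\Lambda e^\ell.\label{eq-strain-V}
\end{align}
Here $z_j$ is a complex function with $1\lesssim|z_j|\lesssim1$, and
\[
E_0=P_+,\qquad E_N=\overline{P_+},\qquad E_j=Q(d_j,\varsigma_j)\quad(0<j<N).
\]

Let $0<j<N$. Locally we can write $V_j=e^{\ell(t^j)}A_jW_j$, where
\[
W_j=\exp\big(i\Lambda_jd_j\cdot x+\varsigma_j\Lambda_j(t-t^j)\big)\,w(d_j,\varsigma_j)
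\]
and $A_j$ is scalar.
By \eqref{eq-frozen}, $|\ell(t)-\ell(t^j)-\varsigma_j\Lambda_j(t-t^j)|\lesssim1$.
Using also \eqref{eq-s-deriv} and $|n_j-\Lambda_jd_j|\leq1\leq\eps\Lambda$, we get
\[
|A_j|\lesssim1,\qquad |\partial^\gamma A_j|\lesssim\eps\Lambda^{|\gamma|}
\quad\text{if }1\leq|\gamma|\leq4.
\]
This implies \eqref{eq-strain-V}.
Since $\Lambda_j^2(\varsigma_j^2-1)=-\omega^2$, it follows from \eqref{eq-shear} that
$(c_*(\partial)+\omega^2)W_j=0$.
Therefore \eqref{eq-res-V} holds with $c_*(\partial)+\omega^2$ in place of $L$.
The difference of the two operators is
\[
\big(c(t,\partial)-c_*(\partial)\big)+L_1+\omega^2(g^{-1}-\Id).
\]
The coefficients of these three terms are $\lesssim\eps$, $\lesssim1$, and
$\lesssim\eps\Lambda^2$, respectively.
Each of the first two differentiations of a coefficient increases its bound by
at most a factor $1/\eps\leq\Lambda$. This proves \eqref{eq-res-V}.

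Now let $j=0$, $0\leq y\leq1$. If $K$ is large, then $\Lambda\lesssim\lambda_K\lesssim\Lambda$.
Furthermore, $|s-s_K|\lesssim\eps\Lambda$ by \eqref{eq-frozen} and Lemma~\ref{lem-rates}(iii).
Integration gives $|\ell-\ell_K|\lesssim1$.
For large $K$ we also have $|\partial^\gamma U_K|\lesssim\Lambda^{|\gamma|}e^\ell$ if $|\gamma|\leq4$,
and $LU_K$ satisfies the bound \eqref{eq-res-V} by Lemma~\ref{lem-amplitude}.
Since $|\partial_t^i\psi(y)|\lesssim(\eps\Lambda)^i$ for $i\leq4$, the commutator
$[L,\psi(y)]U_K$ satisfies it as well.
Estimate \eqref{eq-strain-V} follows from \eqref{eq-near-P} and \eqref{eq-strain-U}.
The case $j=N$ is the same.

Where $j\leq y\leq j+1$, only $V_j$ and $V_{j+1}$ are present, and their cutoffs
add up to one. We have $|\varsigma_j-\varsigma_{j+1}|\lesssim\eps$.
For large $K$, $|\varsigma_1-1|+|\varsigma_{N-1}+1|\lesssim\eps$.
Also $d_1=d_{N-1}=d_+$, because $N$ is even.
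Thus, up to order and up to an error $\lesssim\eps$, $(E_j,E_{j+1})$ is one of the
pairs in Lemma~\ref{lem-indep}. Since $\eps$ is small, \eqref{eq-strain-V} gives
\[
\Lambda e^\ell\lesssim|\Def u|.
\]
The type of $V_j$ is comparable to $\Lambda$ on the support of $V_j$.
By Lemma~\ref{lem-div} and \eqref{eq-res-V}, $|\tau|\lesssim\eps\Lambda e^\ell$.
Hence $|H|\lesssim\eps$.
\end{proof}

\section{The Eigenmode and Its Consequences}
\label{sect-proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Fix $\eps$ small, and then $K$ so large that
Propositions~\ref{prop-cascade} and \ref{prop-centre} apply.
Extend $u$ and $H$ by zero from $\{0<t<\eps\}$ to $\R^3$.
By Proposition~\ref{prop-cascade}, and its counterpart at $t=\eps$,
the extensions are smooth.
The strain of $u$ has no zeros in the open shell, so $\supp u=\{0\leq t\leq\eps\}$.
Choose $\chi\in C_c^\infty((-\eps,2\eps))$, $0\leq\chi\leq1$, with $\chi=1$ on $[0,\eps]$,
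and define the tensor field
\[
C=C_*+\chi(t)(C_0-C_*)+H.
\]
It is smooth and has the required symmetries.
It equals $C_*$ outside a compact set, and $|C-C_*|\lesssim\eps$
by \eqref{eq-C0} and the two propositions.
In particular, it is strongly convex.
By Lemma~\ref{lem-absorb}, equation \eqref{eq-main} holds in the open shell.
It holds trivially outside the closed shell, and so by continuity everywhere.

Since $\eps$ can be taken arbitrarily small, this proves the theorem for $\mu_*=1$
and for one frequency. Multiplication of $C$ by a constant restores $\mu_*$.
If $C$ and $u$ are replaced by $C(\cdot/\varrho)$ and $u(\cdot/\varrho)$, $\varrho>0$,
then $\sup|C-C_*|$ is unchanged and the frequency is divided by $\varrho$.
So every positive frequency is attained.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Take an example from Theorem~\ref{thm-main} and dilate it until
$\|C-C_*\|_{C^N}\leq\eps$. Let $\omega$ be its frequency, and let $B$ be an open ball
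which contains the supports of $u$ and of $C-C_*$.

The operator $-\divg C\Def$ is nonnegative.
Weyl sequences for the constant coefficient operator can be translated away from $B$.
So the essential spectrum is $[0,\infty)$, and the eigenvalue $\omega^2$ lies in
its interior. This is (i).

In (ii), $t$ denotes time. The field $\cos(\omega t)\,u$ solves the wave equation and
vanishes near $\partial B$.
Let $v$ be any solution in $B$ which starts from rest; no boundary condition is needed.
Since $u\in C_c^\infty(B)$, the function $f(t)=\int_Bv\cdot u\,dx$ satisfies
$f''+\omega^2f=0$ and $f(0)=f'(0)=0$.
Thus $v$ is orthogonal to $u$ at all times.

For (iii), extend $C$ periodically from a cube which contains $\overline B$.
The lattice translates of $u$ are mutually orthogonal eigenfunctions with
eigenvalue $\omega^2$.
\end{proof}

\begin{remark}
The mode is not affected by the medium outside its support.
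Therefore any smooth elastic medium, of any anisotropy and density,
can be changed inside a given ball so as to carry a compactly supported mode
of a given frequency.
Shrink the example until it fits into the ball, multiply its tensor by a constant
to adjust the frequency, and join the tensor and the density to those of the given
medium by convex combinations off $\supp u$.
With disjoint balls one obtains any finite set of positive eigenvalues,
with multiplicities as large as desired.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AlessandriniMorassi}
G.~Alessandrini and A.~Morassi,
\emph{Strong unique continuation for the Lam\'e system of elasticity},
Comm. Partial Differential Equations \textbf{26} (2001).

\bibitem{BirmanSuslina}
M.~Sh. Birman and T.~A. Suslina,
\emph{Absolute continuity of the spectrum of the periodic operator of elasticity
theory for constant shear modulus},
Nonlinear Problems in Mathematical Physics and Related Topics II, Kluwer/Plenum, 2002.

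\bibitem{CNO}
C.~I. C\^arstea, G.~Nakamura, and L.~Oksanen,
\emph{Uniqueness for the inverse boundary value problem of piecewise homogeneous
anisotropic elasticity in the time domain},
Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem{DehmanRobbiano}
B.~Dehman and L.~Robbiano,
\emph{La propri\'et\'e du prolongement unique pour un syst\`eme elliptique.
Le syst\`eme de Lam\'e}, J. Math. Pures Appl. \textbf{72} (1993).

\bibitem{Demchenko}
M.~N. Demchenko,
\emph{Nonunique continuation for the Maxwell system},
J. Math. Sci. (N.Y.) \textbf{185} (2012).

\bibitem{EINT}
M.~Eller, V.~Isakov, G.~Nakamura, and D.~Tataru,
\emph{Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems},
Nonlinear Partial Differential Equations and Their Applications,
Coll\`ege de France Seminar XIV, North-Holland, 2002.

\bibitem{Filonov}
N.~Filonov,
\emph{Second-order elliptic equation of divergence form having a compactly
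supported solution}, J. Math. Sci. (N.Y.) \textbf{106} (2001).

\bibitem{Hansen}
S.~Hansen,
\emph{Rayleigh-type surface quasimodes in general linear elasticity},
Anal. PDE \textbf{4} (2011).

\bibitem{Hormander}
L.~H\"ormander,
\emph{Non-uniqueness for the Cauchy problem},
Fourier Integral Operators and Partial Differential Equations,
Lecture Notes in Math., vol.~459, Springer, 1975.

\bibitem{KochTataru}
H.~Koch and D.~Tataru,
\emph{Carleman estimates and absence of embedded eigenvalues},
Comm. Math. Phys. \textbf{267} (2006).

\bibitem{Kuchment}
P.~Kuchment,
\emph{Floquet Theory for Partial Differential Equations}, Birkh\"auser, 1993.

\bibitem{Leis}
R.~Leis,
\emph{Initial Boundary Value Problems in Mathematical Physics},
Teubner and Wiley, 1986.

\bibitem{LNUW}
C.-L. Lin, G.~Nakamura, G.~Uhlmann, and J.-N. Wang,
\emph{Quantitative strong unique continuation for the Lam\'e system with less
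regular coefficients}, Methods Appl. Anal. \textbf{18} (2011).

\bibitem{Miller}
K.~Miller,
\emph{Nonunique continuation for uniformly parabolic and elliptic equations in
self-adjoint divergence form with H\"older continuous coefficients},
Arch. Rational Mech. Anal. \textbf{54} (1974).

\bibitem{NakamuraWang}
G.~Nakamura and J.-N. Wang,
\emph{Unique continuation for the two-dimensional anisotropic elasticity system
and its applications to inverse problems},
Trans. Amer. Math. Soc. \textbf{358} (2006).

\bibitem{Plis}
A.~Pli\'s,
\emph{A smooth linear elliptic differential equation without any solution in a sphere},
Comm. Pure Appl. Math. \textbf{14} (1961).

\bibitem{Powell}
M.~J.~D. Powell,
\emph{A new algorithm for unconstrained optimization},
Nonlinear Programming, Academic Press, 1970.

\bibitem{Rellich}
F.~Rellich,
\emph{\"Uber das asymptotische Verhalten der L\"osungen von $\Delta u+\lambda u=0$
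in unendlichen Gebieten}, Jber. Deutsch. Math.-Verein. \textbf{53} (1943).

\bibitem{Stroh}
A.~N. Stroh,
\emph{Steady state problems in anisotropic elasticity},
J. Math. and Phys. \textbf{41} (1962).

\bibitem{Tataru}
D.~Tataru,
\emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and
Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995).

\bibitem{Weck}
N.~Weck,
\emph{Au{\ss}enraumaufgaben in der Theorie station\"arer Schwingungen inhomogener
elastischer K\"orper}, Math. Z. \textbf{111} (1969).

\end{thebibliography}

\end{document}
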